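\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title[Sums of Pauli eigenvalues]{Sums of Pauli eigenvalues are asymptotically maximal for zero magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every bounded plane domain of area $A$, the supremum over all magnetic fields of the sum of the first $n$ Dirichlet eigenvalues of the Pauli operator is shown to be asymptotic to $\pi n^2/A$, which is the value for zero field. The supremum of the $n$th eigenvalue is asymptotic to $4\pi n/A$, twice the value for zero field. Analogous results hold on closed surfaces and for nonabelian gauge fields. They determine the sharp asymptotic constant in the Vafa--Witten inequality in two dimensions.

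Three inequalities without error terms are proved as well. A periodic vector potential can only lower the energy of a planar electron gas. A compactly supported field can only raise its partition function, which proves the paramagnetic conjecture of Hogreve, Schrader and Seiler for the plane without electric potential. And on triangles, parallelograms and other periodic tiles, Kr\"oger's bound for Neumann eigenvalue sums holds in every bounded field.
\end{abstract}

\maketitle

\section{\bf Introduction}

How much energy can a magnetic field add to a system of $n$ noninteracting fermions confined to a plane region? The energy is the sum of the first $n$ eigenvalues of the one-particle operator, and so the question asks for upper bounds on eigenvalue sums.

Laugesen, Liang and Roy \cite{LLR} found such bounds for spinless particles in a constant field, on linear images of rotationally symmetric domains. They raised the problem of treating arbitrary domains. In this paper both the domain and the field are arbitrary, and the bounds do not depend on the field at all.

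For that to be possible the particles must have spin, since the Dirichlet energy levels of a spinless particle in a constant field $\beta$ all exceed $|\beta|$. An electron is described by the \emph{Pauli operator}
\begin{equation} \label{pauli}
P = \begin{pmatrix} (i\nabla+F)^2 - b & 0 \\ 0 & (i\nabla+F)^2 + b \end{pmatrix},
\qquad b = \partial_1 F_2 - \partial_2 F_1 ,
\end{equation}
where $F$ is the vector potential and $b$ is the field. Two effects compete in \eqref{pauli}. The orbital motion is diamagnetic and tends to raise the energy, while the spin is paramagnetic and tends to lower it. We will show that in two dimensions the orbital effect never prevails in the bulk, however strong or irregular the field may be.

Write $\lambda_1(F) \leq \lambda_2(F) \leq \dots$ for the Dirichlet eigenvalues of $P$. Our main result, Theorem~\ref{main}, is a lower bound on their Riesz mean that is uniform in $F$. It has the following consequence.

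\begin{corollary} \label{sup}
Let $\Omega$ be a bounded plane domain of area $A$. Then
\begin{equation} \label{supeq}
\lim_{n \to \infty} \sup_F \frac{\lambda_1(F) + \dots + \lambda_n(F)}{n^2} = \frac{\pi}{A} ,
\qquad
\lim_{n \to \infty} \sup_F \frac{\lambda_n(F)}{n} = \frac{4\pi}{A} ,
\end{equation}
where the suprema are taken over all bounded vector potentials. The first limit is achieved by the zero field, and the second by constant fields.

The same limits hold for the squares of the eigenvalues of the twisted Dirac operator on a closed Riemannian spin surface of area $A$. For gauge fields of rank $r$, in either setting, $A$ is replaced by $rA$.
\end{corollary}

The proof is in Section~\ref{sup_proof}.

Without a field, Weyl's law gives $\lambda_n \sim 2\pi n/A$. Thus a field can double an individual eigenvalue but, to leading order, can do no more than that, and it cannot increase the sum at all. Note that the supremum in \eqref{supeq} is taken \emph{before} the limit. For a fixed field the sum obeys Weyl's law. The difficulty is that the field may depend on $n$, and may change sign on scales much shorter than the wavelength.

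When there is no boundary, or when the domain is a periodic tile with Neumann conditions, the method gives inequalities with no error term (Theorems~\ref{periodic}--\ref{tile}). For example, the Neumann eigenvalues of $P$ on a triangle or parallelogram satisfy
\[
\mu_1 + \dots + \mu_n \leq \frac{\pi n^2}{A}
\]
for each $n \geq 1$ and each bounded field.

The method is to couple the spectra of the two spin components. Given an eigenvalue of each, we spread a mass uniformly over the interval between them, the mass being the squared overlap of the two eigenfunctions. For a periodic potential the resulting measure turns out to be \emph{exactly} the free density of states. Convexity then compares this measure with the true spectrum.

\subsection*{Prior work}
Vafa and Witten \cite{VW} proved that on a closed spin manifold of dimension $d$, the $n$th eigenvalue of the twisted Dirac operator is at most $Cn^{1/d}$ in absolute value, with $C$ independent of the gauge field. See also Atiyah \cite{At}. Their argument is topological and does not give the best constant. Sharp forms have been studied for the first eigenvalue, on flat tori by Anghel \cite{An} and on spheres by Herzlich \cite{He}. We know of no earlier determination of the asymptotic constant. Corollary~\ref{sup} shows it equals $\sqrt{4\pi/A}$ when $d=2$ and $r=1$.

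Hogreve, Schrader and Seiler \cite{HSS} conjectured that switching on a magnetic field can only increase the partition function of the Pauli operator. Avron and Simon \cite{AS} disproved the conjecture in the presence of an electric potential. Without a potential, the corresponding inequality for the fermion determinant was obtained on the lattice by Brydges, Fr\"ohlich and Seiler \cite{BFS}. That inequality concerns an integral of the partition function over all temperatures. Theorem~\ref{plane} proves the conjectured inequality in the plane at each temperature, and for periodic potentials Theorem~\ref{periodic} replaces the exponential by an arbitrary convex function.

The trace identity behind these results (Lemma~\ref{identity}) was suggested by a recent note of Speciel \cite{Sp}. He bounds Dirichlet eigenvalues of the ordinary Laplacian from below, using a formula of Berger and Shaw \cite{BS} that expresses area as the trace of a commutator. Our identity can also be regarded as a commutator sum rule of the kind studied by Harrell and Stubbe \cite{HS}, or as a form of the two-dimensional gauge anomaly. Varying the flat part of the connection is a device that goes back to \cite{VW}. The further ingredients here are the coupling of the two spin components, and a way of passing to Dirichlet conditions without any control on the field (Lemma~\ref{square}).

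\subsection*{Bounds for spinless particles}
Without a field, the sum of the first $n$ eigenvalues of the Laplacian is at least $2\pi n^2/A$ under Dirichlet conditions (Li and Yau \cite{LY}) and at most $2\pi n^2/A$ under Neumann conditions (Kr\"oger \cite{Kr}). Erd\H{o}s, Loss and Vougalter \cite{ELV} extended the Dirichlet bound to constant fields. Frank, Loss and Weidl \cite{FLW} showed that a constant field can push an individual eigenvalue down to half of its Weyl value. The doubling in \eqref{supeq} is a counterpart of their result for upper bounds.

The geometrically sharp upper bounds of \cite{LLR} were carried over to starlike domains by Laugesen and Siudeja \cite{LS}. Our theorems give upper bounds for spinless particles in variable fields, with the leading constant of Weyl's law; see \eqref{spinless}.

\subsection*{Limitations and higher dimensions}
Our bounds have sharp constants but do not single out an extremal shape. In particular they do not settle the isoperimetric conjecture of Fournais and Helffer \cite{FH} for the spinless Neumann ground state. The error term in Theorem~\ref{main} depends only on the domain, but we do not estimate its rate of decay. The proof is two-dimensional, and we do not know the analogue of \eqref{supeq} in three dimensions.

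\section{\bf Assumptions and notation}
\label{notation}

\subsection*{Vector potentials}
Planck's constant equals $1$ throughout. A \emph{potential of rank $r$} is a pair $F=(F_1,F_2)$ of bounded measurable functions whose values are Hermitian $r \times r$ matrices. Ordinary magnetic fields have $r=1$. Put
\[
a = (i\partial_1+F_1) + i(i\partial_2+F_2), \qquad
a^* = (i\partial_1+F_1) - i(i\partial_2+F_2) ,
\]
and define the Dirac and Pauli operators by
\[
\D = \begin{pmatrix} 0 & a^* \\ a & 0 \end{pmatrix}, \qquad
P = \D^2 = \begin{pmatrix} K_+ & 0 \\ 0 & K_- \end{pmatrix}, \qquad K_+ = a^*a, \quad K_- = aa^* .
\]
When $r=1$ and the field $b$ is bounded, $K_\pm = (i\nabla+F)^2 \mp b$, in agreement with \eqref{pauli}.

\subsection*{Eigenvalues}
On a bounded open set $\Omega \subset \R^2$, the \emph{Dirichlet} operators $K_+$ and $K_-$ are defined by the forms $\|au\|^2$ and $\|a^*u\|^2$ on $H^1_0(\Omega;\C^r)$. When $F=0$ both forms equal $\|\nabla u\|^2$. Since $F$ is bounded, the forms are closed and the spectrum is discrete. The eigenvalues of $P = K_+ \oplus K_-$ are
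\[
0 \leq \lambda_1 \leq \lambda_2 \leq \dots \to \infty .
\]

On a closed Riemannian surface with a spin structure, a potential of rank $r$ means a Hermitian vector bundle of rank $r$ with a smooth unitary connection. There $\lambda_j$ denotes the $j$th eigenvalue of the square of the twisted Dirac operator.

For \emph{Neumann} conditions we take $r=1$ and $b \in L^\infty$, and assume $\Omega$ is a simply connected Lipschitz domain. The eigenvalues $\mu_1 \leq \mu_2 \leq \dots$ of $P$ come from the two forms
\begin{equation} \label{neumannform}
\int_\Omega \big( |(i\nabla+F)u|^2 \mp b|u|^2 \big) \, dx , \qquad u \in H^1(\Omega;\C) .
\end{equation}
By gauge invariance they depend only on $b$. They do not change when $b$ is replaced by $-b$, because complex conjugation interchanges the two forms. Nor do they change when the domain and field are moved by an isometry.

\subsection*{Periodic potentials}
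Suppose $F$ is periodic with respect to a lattice $\Gamma$, and let $\T=\R^2/\Gamma$, with area $|\T|$. For $\zeta \in \C \simeq \R^2$, add the constant vector $\zeta$ to $F$. This replaces $a$ by $a+\zeta$ and $a^*$ by $a^*+\overline{\zeta}$. The resulting operator $\D_\zeta$ is self-adjoint on $H^1(\T;\C^{2r})$, and the operators $P_\zeta=\D_\zeta^2$ are the Bloch fibers of $P$ on $\R^2$.

Translating $\zeta$ by a vector $k$ in the dual lattice $\Gamma^*=\{ k : k \cdot \Gamma \subset 2\pi\Z \}$ conjugates $\D_\zeta$ by the function $e^{ik \cdot x}$. We write $\avg_\zeta$ for the mean over $\R^2/\Gamma^*$.

\subsection*{Operator notation}
For $\kappa>0$ let $G_\pm = (K_\pm+\kappa)^{-1}$. The Schatten class of order $p$ is $S_p$, with norm $\|\cdot\|_p$. We use H\"older's inequality for these norms, and the fact that $\Tr XY$ increases with each of the nonnegative operators $X$ and $Y$.

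\section{\bf The main results: sharp bounds that do not depend on the field}
\label{results}

\subsection*{Arbitrary domains and surfaces}

\begin{theorem} \label{main}
Let $\Omega$ be a bounded plane domain or a closed Riemannian spin surface, with area $A$. For each $\e>0$ there is a number $\Lambda_0=\Lambda_0(\Omega,\e)$ such that
\begin{equation} \label{maineq}
\sum_j (\Lambda-\lambda_j)_+ \geq (1-\e) \frac{rA}{4\pi} \Lambda^2
\end{equation}
for all $\Lambda \geq \Lambda_0$, all $r \geq 1$, and all potentials of rank $r$.
\end{theorem}

The proof is in Section~\ref{main_proof}. The constant $rA/4\pi$ is the one in Weyl's law, and so it cannot be increased.

No regularity of the boundary is needed. By the minimax principle, \eqref{maineq} also holds for every semibounded form that extends the Dirichlet form. This covers Neumann and Robin--de Gennes conditions, and the square of any self-adjoint realization of $\D$ with discrete spectrum.

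\subsection*{Paramagnetism}

\begin{theorem} \label{periodic}
Let $F$ be a periodic potential of rank $r$. If $\Phi : [0,\infty) \to [0,\infty)$ is continuous and convex and tends to $0$ at infinity, then
\begin{equation} \label{periodiceq}
\frac{1}{|\T|} \avg_\zeta \Tr \Phi(P_\zeta) \geq \frac{r}{2\pi} \int_0^\infty \Phi(E) \, dE .
\end{equation}
Equality holds when $F=0$. If $r=1$ and $\Phi$ is strictly convex and integrable, then equality holds only when the field $b$ vanishes.
\end{theorem}

The proof is in Section~\ref{periodic_proof}.

The left side of \eqref{periodiceq} is the integral of $\Phi$ against the density of states. Choosing $\Phi(E)=(\Lambda-E)_+$ shows that the ground state energy of the electron gas, at each density, is largest for zero field. Choosing $\Phi(E)=\log(1+e^{(\Lambda-E)/\theta})$ gives the same conclusion for the free energy at temperature $\theta$.

For a smooth field $b$ on the whole plane, let $p_b(t,x)$ be the heat kernel of $P$ on the diagonal, summed over the two spin components. Thus $p_0=1/2\pi t$.

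\begin{theorem} \label{plane}
If $b \in C^\infty_c(\R^2)$ and $t>0$, then $p_b(t,\cdot)-p_0(t,\cdot)$ is integrable and
\[
\int_{\R^2} \big( p_b(t,x) - p_0(t,x) \big) \, dx \geq 0 .
\]
\end{theorem}

The total flux may have any value. The proof is in Section~\ref{plane_proof}.

\subsection*{Neumann eigenvalues}
Call $\Omega$ a \emph{periodic tile} if there are finitely many congruent copies of $\Omega$ whose translates under some lattice are disjoint and cover the plane up to a null set. Every triangle and every quadrilateral is a periodic tile.

\begin{theorem} \label{tile}
Let $\Omega$ be a simply connected Lipschitz domain of area $A$ that is a periodic tile. Then for every field $b \in L^\infty(\Omega)$,
\[
\sum_j (\Lambda-\mu_j)_+ \geq \frac{A}{4\pi} \Lambda^2 \quad (\Lambda \geq 0), \qquad
\mu_1+\dots+\mu_n \leq \frac{\pi n^2}{A} \quad (n \geq 1) .
\]
\end{theorem}

The proof is in Section~\ref{tile_proof}. For $b=0$ these are Kr\"oger's inequalities, with each eigenvalue counted twice. We do not know whether the tiling assumption can be removed.

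The results say something about spinless particles too. If $|b| \leq \beta$, then $P+\beta$ dominates two copies of $(i\nabla+F)^2$. Applying Theorem~\ref{tile} to $2n$ eigenvalues shows that the Neumann eigenvalues $\widetilde{\mu}_j$ of $(i\nabla+F)^2$ on such a tile satisfy
\begin{equation} \label{spinless}
\widetilde{\mu}_1 + \dots + \widetilde{\mu}_n \leq \frac{2\pi n^2}{A} + n\beta .
\end{equation}
By Corollary~\ref{sup}, the same bound holds for Dirichlet eigenvalues on an arbitrary bounded domain, once the first term is multiplied by a factor $1+o(1)$ that depends only on the domain and on $n$.

\section{\bf Trace identities}
\label{identities}

\subsection*{The pairing measure}
Let $K_+$ and $K_-$ be nonnegative operators on the same Hilbert space, with resolvents in $S_2$. Choose orthonormal eigenbases $K_+u_j=s_ju_j$ and $K_-v_k=t_kv_k$. Write $U_{s,t}$ for the uniform probability measure on the interval with endpoints $s$ and $t$, which is a point mass when $s=t$. The \emph{pairing measure} of the two operators is
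\[
m = \sum_{j,k} |\langle u_j , v_k \rangle|^2 \, U_{s_j,t_k} .
\]

\begin{lemma} \label{pairing}
For each $\kappa>0$,
\begin{equation} \label{stieltjes}
\int \frac{dm(E)}{(E+\kappa)^2} = \Tr G_+G_- .
\end{equation}
For each convex function $\Phi \geq 0$ on $[0,\infty)$,
\begin{equation} \label{convexity}
2 \int \Phi \, dm \leq \Tr \Phi(K_+) + \Tr \Phi(K_-) .
\end{equation}
If $\Phi$ is strictly convex and the two sides of \eqref{convexity} are finite and equal, then $K_+=K_-$.
\end{lemma}

\begin{proof}
The mean of $(E+\kappa)^{-2}$ between $s$ and $t$ equals $(s+\kappa)^{-1}(t+\kappa)^{-1}$, which gives \eqref{stieltjes}. The mean of $\Phi$ between $s$ and $t$ is at most $(\Phi(s)+\Phi(t))/2$. The weights $|\langle u_j,v_k \rangle|^2$ sum to $1$ over either index, and so \eqref{convexity} follows.

In the case of equality, strict convexity forces $\langle u_j,v_k \rangle=0$ whenever $s_j \neq t_k$. The two operators then have the same eigenspaces and eigenvalues.
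\end{proof}

To recover the measure from \eqref{stieltjes} we use Karamata's approximation argument.

\begin{lemma} \label{approx}
Given $\varphi \in C_c[0,\infty)$ and $\eta>0$, there are finitely many numbers $c_i \in \R$ and $\kappa_i>0$ such that
\[
\Big| \varphi(E) - \sum_i \frac{c_i}{(E+\kappa_i)^2} \Big| \leq \frac{\eta}{(E+1)^2} , \qquad E \geq 0 .
\]
\end{lemma}

\begin{proof}
Put $y=1/(E+1)$. Then $(E+1)^2\varphi(E)$ is a continuous function of $y \in [0,1]$, and
\[
\frac{(E+1)^2}{(E+\kappa)^2} = \big( 1+(\kappa-1)y \big)^{-2} .
\]
The closed span of these functions in $C[0,1]$ contains their derivatives with respect to $\kappa$ at $\kappa=1$. The derivatives are nonzero multiples of $1,y,y^2,\dots$, and so the Weierstrass theorem applies.
\end{proof}

\subsection*{An identity that holds for every potential}
In the next lemma, $G_\pm$ are the resolvents of the two components of $P_\zeta$ on the torus.

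\begin{lemma} \label{identity}
Let $F$ be a periodic potential of rank $r$, and let $g$ be a bounded real function on $\T$. Then for each $\kappa>0$,
\begin{equation} \label{identityeq}
\avg_\zeta \Tr ( g \, G_+ G_- ) = \frac{r}{4\pi\kappa} \int_\T g \, dx .
\end{equation}
\end{lemma}

\begin{proof}
Write $\kappa=\sigma^2$ with $\sigma>0$, and let
\[
R = R^\sigma = (\D_\zeta - i\sigma)^{-1} = (\D_\zeta+i\sigma)(P_\zeta+\kappa)^{-1} .
\]
The diagonal blocks of $R$ are $R_{11}=i\sigma G_+$ and $R_{22}=i\sigma G_-$. Put
\[
J(\sigma) = \avg_\zeta \Tr ( g \, \kappa G_+G_- ) = - \avg_\zeta \Tr ( g R_{11}R_{22} ) .
\]
We will show that $J$ is constant and then evaluate it at infinity.

\smallskip
\emph{Step 1: Schatten classes.}
Let $R^0$ be the resolvent for $F=0$. Its singular values are $(|k+\zeta|^2+\kappa)^{-1/2}$ for $k \in \Gamma^*$, each repeated $2r$ times. Hence $R^0 \in S_p$ for all $p>2$. The operator $\D_\zeta$ differs from the free one by a bounded operator $V$ that does not depend on $\zeta$, and so $R=R^0-R^0VR$ lies in the same classes.

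The Neumann series shows that $R$ depends smoothly on $\zeta$ as an element of $S_3$. The operators $G_\pm$ are the diagonal blocks of $R^*R$, and so they depend smoothly on $\zeta$ in $S_{3/2}$.

\smallskip
\emph{Step 2: $J$ is constant.}
The Wirtinger derivative of $\D_\zeta$ with respect to $\overline{\zeta}$ is $\left( \begin{smallmatrix} 0 & 1 \\ 0 & 0 \end{smallmatrix} \right)$. Differentiating the resolvent and taking the upper right block gives
\begin{equation} \label{derivative}
\frac{\partial}{\partial \overline{\zeta}} R_{12} = - R_{11}R_{22} .
\end{equation}
The block $R_{12}$ need not be of trace class. However, for two parameters $\sigma,\tau>0$ the resolvent identity gives
\[
R^\sigma_{12} - R^\tau_{12} = i(\sigma-\tau) \big( R^\sigma_{11} R^\tau_{12} + R^\sigma_{12} R^\tau_{22} \big) .
\]
Each product on the right has one factor in $S_{3/2}$ and one in $S_3$. Thus the difference is a smooth function of $\zeta$ with values in $S_1$, and
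\[
h(\zeta) = \Tr \big( g (R^\sigma_{12} - R^\tau_{12}) \big)
\]
is smooth. It is $\Gamma^*$-periodic, because $g$ commutes with $e^{ik \cdot x}$. The derivative of a periodic function has mean zero, and so by \eqref{derivative},
\[
J(\sigma) - J(\tau) = \avg_\zeta \frac{\partial h}{\partial \overline{\zeta}} = 0 .
\]

\smallskip
\emph{Step 3: the value of $J$.}
Let $\sigma \geq \max\{1,2\|V\|\}$. Uniformly in $\zeta$ one has
\[
\sum_{k \in \Gamma^*} (|k+\zeta|^2+\sigma^2)^{-2} \leq C\sigma^{-2} .
\]
Hence $\|R^0\|_4^2 \leq C/\sigma$, and the diagonal blocks of $R^0$ are bounded in $S_2$. Since $R=R^0(1+VR^0)^{-1}$ and $\|VR^0\| \leq 1/2$, we have $\|R\|_4 \leq 2\|R^0\|_4$. Therefore
\[
\|R-R^0\|_2 \leq \|R^0\|_4 \|V\| \|R\|_4 \leq C/\sigma .
\]
It follows that $\|R_{11}R_{22}-R^0_{11}R^0_{22}\|_1 \to 0$ as $\sigma \to \infty$, uniformly in $\zeta$.

For $F=0$, computing the trace in the basis of exponentials gives
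\[
J(\sigma) = \frac{r}{(2\pi)^2} \int_{\R^2} \frac{\kappa \, d\xi}{(|\xi|^2+\kappa)^2} \int_\T g \, dx = \frac{r}{4\pi} \int_\T g \, dx .
\]
By Step 2, $J$ has this value for every $F$ and every $\sigma$.
\end{proof}

The constants in Step 3 depend on the potential, but they have disappeared from the conclusion. This is the source of the uniformity in Theorem~\ref{main}.

\section{\bf Proof of Theorem~\ref{main}}
\label{main_proof}

We treat a square first. It will be regarded as a torus by extending the potential periodically. The extension may have large jumps along the seams, and the jumps may carry a great many states of low energy. So we cannot simply cut off the eigenfunctions of the torus. Instead we estimate the mixed trace in \eqref{stieltjes}, whose size on the torus is known exactly.

\begin{lemma} \label{square}
Let $Q$ be an open square of side $\ell$, carrying a potential of rank $r$. Write $G^D_\pm$ for the Dirichlet resolvents at $\kappa>0$, and put $\delta=(\kappa\ell^2)^{-1/4}$. Then
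\[
(1-12\delta) \frac{r\ell^2}{4\pi\kappa} \leq \Tr G^D_+G^D_- \leq \frac{r\ell^2}{4\pi\kappa} .
\]
\end{lemma}

\begin{proof}
Let $\T$ be the torus with fundamental domain $Q$, and identify $L^2(Q)$ with $L^2(\T)$. Adding a constant $\zeta$ to the potential conjugates both Dirichlet operators by the same function $e^{i\zeta \cdot x}$. Hence $\Tr G_+^DG_-^D$ does not depend on $\zeta$. We will compare the Dirichlet and periodic operators at the same value of $\zeta$, and then average.

\smallskip
\emph{Upper bound.}
Since $H^1_0(Q) \subset H^1(\T)$, we have $G^D_\pm \leq G_\pm$. Thus $\Tr G^D_+G^D_- \leq \Tr G_+G_-$. Now apply Lemma~\ref{identity} with $g=1$.

\smallskip
\emph{Lower bound.}
We may assume $\delta<1/12$. Define
\[
\chi(x) = \min \{ 1 , \operatorname{dist}(x,\partial Q)/\delta\ell \} .
\]
Then $|\nabla\chi| \leq 1/\delta\ell=\delta\sqrt{\kappa}$ and $\int_Q \chi^2 \, dx \geq (1-4\delta)\ell^2$.

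Let $q(u)=\|(a+\zeta)u\|^2+\kappa\|u\|^2$. If $u \in H^1(\T)$ then $\chi u \in H^1_0(Q)$. The commutator of $a$ with $\chi$ is multiplication by a function of modulus $|\nabla\chi|$, and so the triangle inequality gives
\[
q(\chi u)^{1/2} \leq q(u)^{1/2} + \delta\sqrt{\kappa} \, \|u\| \leq (1+\delta) q(u)^{1/2} .
\]
Therefore, for $f \in L^2$,
\begin{align*}
\langle f , G_+^D f \rangle
& = \sup_{w \in H^1_0(Q)} \big( 2\Real \langle f,w \rangle - q(w) \big) \\
& \geq \sup_{u \in H^1(\T)} \big( 2\Real \langle \chi f,u \rangle - (1+\delta)^2 q(u) \big)
= (1+\delta)^{-2} \langle \chi f , G_+ \chi f \rangle .
\end{align*}
The same argument applies to $a^*$. Thus $G^D_\pm \geq (1+\delta)^{-2} \chi G_\pm \chi$, and
\begin{equation} \label{cutoff}
\Tr G_+^DG_-^D \geq (1+\delta)^{-4} \, \mathcal{B}(\chi^2,\chi^2) ,
\end{equation}
where for bounded real functions $f$ and $g$ we define
\[
\mathcal{B}(f,g) = \avg_\zeta \Tr ( G_+ f \, G_- g ) .
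\]

The trace in this definition is the Hilbert--Schmidt inner product of the operators $G_+^{1/2}fG_-^{1/2}$ and $G_+^{1/2}gG_-^{1/2}$. Hence $\mathcal{B}$ satisfies the Cauchy--Schwarz inequality. Lemma~\ref{identity} evaluates $\mathcal{B}(1,g)$ for every $g$, and so
\[
\mathcal{B}(\chi^2,\chi^2) \geq \frac{|\mathcal{B}(1,\chi^2)|^2}{\mathcal{B}(1,1)}
= \frac{r}{4\pi\kappa\ell^2} \Big( \int_Q \chi^2 \, dx \Big)^{\!2}
\geq (1-4\delta)^2 \frac{r\ell^2}{4\pi\kappa} .
\]
Insert this estimate into \eqref{cutoff}, and use $(1-4\delta)^2(1+\delta)^{-4} \geq 1-12\delta$.
\end{proof}

\subsubsection*{Squares}
Let $m$ be the pairing measure of the two Dirichlet operators on $Q$. For $\Lambda>0$, define a rescaled measure $m_\Lambda$ by
\[
\int \varphi \, dm_\Lambda = \frac{4\pi}{r\ell^2\Lambda} \int \varphi(E/\Lambda) \, dm(E) .
\]
Formula \eqref{stieltjes} and Lemma~\ref{square}, applied at $\kappa\Lambda$, give
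\[
\frac{1-12(\kappa\Lambda\ell^2)^{-1/4}}{\kappa} \leq \int \frac{dm_\Lambda(E)}{(E+\kappa)^2} \leq \frac{1}{\kappa} = \int_0^\infty \frac{dE}{(E+\kappa)^2} .
\]
Take $\varphi(E)=(1-E)_+$ in Lemma~\ref{approx}. The last display then implies
\[
\Big| \int (1-E)_+ \, dm_\Lambda - \frac{1}{2} \Big| \leq 2\eta + 12(\Lambda\ell^2)^{-1/4} \sum_i |c_i| \kappa_i^{-5/4} .
\]
The numbers $c_i$ and $\kappa_i$ depend only on $\eta$. So the left side tends to $0$ as $\Lambda \to \infty$, uniformly in the rank and the potential. By \eqref{convexity},
\[
\sum_j (\Lambda-\lambda_j)_+ \geq 2\int (\Lambda-E)_+ \, dm = \frac{r\ell^2\Lambda^2}{4\pi} \cdot 2\int (1-E)_+ \, dm_\Lambda .
\]
This proves the theorem for squares.

\subsubsection*{Plane domains}
Choose finitely many disjoint open squares in $\Omega$, with total area at least $(1-\e/2)A$. By the minimax principle, the left side of \eqref{maineq} is at least the sum of the corresponding quantities for the squares. Apply the theorem to each square, with $\e/2$ in place of $\e$.

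\subsubsection*{Closed surfaces}
In isothermal coordinates the metric is $\rho^2|dx|^2$. Choose finitely many disjoint coordinate squares $Q$, each compactly contained in its chart, such that
\[
\sum_Q \rho_Q^2 |Q| \geq (1-\e/2)A , \qquad \text{where } \rho_Q = \inf_Q \rho .
\]
This choice involves only the metric. On each square, a unitary trivialization of the bundle turns the connection into a bounded potential $F$ of rank $r$.

By conformal covariance \cite[Theorem~II.5.24]{LM}, the twisted Dirac operator of the surface maps $\rho^{-1/2}\psi$ to $\rho^{-3/2}\D\psi$, where $\D$ is the flat operator with potential $F$. For $\psi \in H^1_0(Q;\C^{2r})$, the Rayleigh quotient of $\rho^{-1/2}\psi$ on the surface is therefore
\[
\frac{\int_Q \rho^{-1}|\D\psi|^2 \, dx}{\int_Q \rho |\psi|^2 \, dx} \leq \rho_Q^{-2} \, \frac{\int_Q |\D\psi|^2 \, dx}{\int_Q |\psi|^2 \, dx} .
\]
Write $\lambda_j^Q$ for the flat Dirichlet eigenvalues on $Q$. The minimax principle and the theorem for squares give, for all large $\Lambda$,
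\[
\sum_j (\Lambda-\lambda_j)_+ \geq \sum_Q \rho_Q^{-2} \sum_j (\rho_Q^2\Lambda-\lambda_j^Q)_+ \geq (1-\e/2) \frac{r\Lambda^2}{4\pi} \sum_Q \rho_Q^2|Q| .
\]
Inequality \eqref{maineq} follows.

\section{\bf Proof of Corollary~\ref{sup}}
\label{sup_proof}

Fix the rank $r$.

\subsubsection*{Upper bounds}
Let $0<\e<1$ and $c=(1-\e)rA/4\pi$. If $\lambda_n \leq \Lambda_0$ then the sum of the first $n$ eigenvalues is at most $n\Lambda_0$. Otherwise we may take $\Lambda=\lambda_n$ in \eqref{maineq}, and obtain
\[
n\lambda_n - (\lambda_1+\dots+\lambda_n) \geq c\lambda_n^2 .
\]
The sum is then at most $n\lambda_n-c\lambda_n^2 \leq n^2/4c$. Since the eigenvalues are nonnegative, we also get $\lambda_n \leq n/c$. Thus for every potential,
\[
\lambda_1+\dots+\lambda_n \leq \max \Big\{ n\Lambda_0 , \frac{\pi n^2}{(1-\e)rA} \Big\} , \qquad
\lambda_n \leq \max \Big\{ \Lambda_0 , \frac{4\pi n}{(1-\e)rA} \Big\} .
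\]
Let $n \to \infty$ and then $\e \to 0$.

\subsubsection*{Sharpness for sums}
When $F=0$ on a plane domain, $P$ consists of $2r$ copies of the Dirichlet Laplacian. The Li--Yau inequality \cite{LY} gives $\lambda_1+\dots+\lambda_n \geq \pi n^2/rA$ when $2r$ divides $n$, and monotonicity in $n$ handles the other values to leading order. On a closed surface, apply Weyl's law to the trivial connection.

\subsubsection*{Sharpness for individual eigenvalues on a plane domain}
Take $r$ copies of the constant field $\beta>0$. Then $K_- \geq 2\beta$. On the whole plane $K_+ \geq 2\beta(1-\Pi)$, where $\Pi$ is the projection onto the lowest Landau level. The kernel of $\Pi$ has modulus $(\beta/2\pi)e^{-\beta|x-y|^2/4}$.

Fix $0<\eta<1$. If $u \in H^1_0(\Omega)$ and $\|au\|^2<2\beta(1-\eta)\|u\|^2$, then $\langle u,\Pi u \rangle>\eta\|u\|^2$. Hence the number of eigenvalues of $P$ below $2\beta(1-\eta)$ is at most $r$ times the number of eigenvalues above $\eta$ of the scalar operator $T=1_\Omega \Pi 1_\Omega$.

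For $\eta<\tau \leq 1$ one has $\tau+\tau(1-\tau)/\eta \geq 1$. So the latter number is at most $\Tr T+(\Tr T-\Tr T^2)/\eta$. Now $\Tr T=\beta A/2\pi$, while
\[
\Tr T^2 = \frac{\beta}{2\pi} \int_\Omega \int_\Omega \frac{\beta}{2\pi} e^{-\beta|x-y|^2/2} \, dx \, dy = \frac{\beta A}{2\pi} \big( 1+o(1) \big)
\]
as $\beta \to \infty$, because the Gaussian is an approximate identity. Thus at most $(1+o(1))r\beta A/2\pi$ eigenvalues lie below $2\beta(1-\eta)$.

Choose $\beta=(1-\eta)2\pi n/rA$. For large $n$ we conclude that $\lambda_n \geq (1-\eta)^2 4\pi n/rA$. Since $\eta$ is arbitrary, the second limit in \eqref{supeq} follows.

\subsubsection*{Sharpness for individual eigenvalues on a closed surface}
Take $r$ copies of a line bundle of degree $d=\lfloor (n-1)/r \rfloor$, with constant curvature $\beta=2\pi d/A$. Let $\mathcal{K}$ be the Gauss curvature. On one of the two half-spinor bundles, the Lichnerowicz formula \cite[Theorem~II.8.17]{LM} reads
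\[
\D^2 = \nabla^*\nabla + \beta + \mathcal{K}/2 .
\]
The connection Laplacian of a line bundle on a surface dominates both its curvature function and the negative of that function. Here this gives $\nabla^*\nabla \geq \beta-|\mathcal{K}|/2$. Hence $\D^2 \geq 2\beta-\max|\mathcal{K}|$ on that half-spinor bundle.

For large $n$ this bound is positive, and so the kernel of $\D$ has dimension $rd$, by the index theorem. The nonzero eigenvalues on the two half-spinor bundles coincide. Therefore
\[
\lambda_n \geq \lambda_{rd+1} \geq \frac{4\pi d}{A} - \max|\mathcal{K}| = \frac{4\pi n}{rA} - O(1) .
\]

\section{\bf Proof of Theorem~\ref{periodic}}
\label{periodic_proof}

Let $m_\zeta$ be the pairing measure of the two components of $P_\zeta$. By \eqref{stieltjes}, the integral of $(E+\kappa)^{-2}$ against $m_\zeta$ is a continuous periodic function of $\zeta$. Lemma~\ref{identity} shows its mean equals
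\[
\frac{r|\T|}{4\pi\kappa} = \frac{r|\T|}{4\pi} \int_0^\infty \frac{dE}{(E+\kappa)^2} .
\]
Lemma~\ref{approx} now implies, for each $\varphi \in C_c[0,\infty)$, that $\int \varphi \, dm_\zeta$ is continuous in $\zeta$ and
\begin{equation} \label{exact}
\avg_\zeta \int \varphi \, dm_\zeta = \frac{r|\T|}{4\pi} \int_0^\infty \varphi(E) \, dE .
\end{equation}
In other words, the averaged pairing measure is the free density of states of one spin component.

By monotone convergence, \eqref{exact} holds with $\varphi=\Phi$. Averaging \eqref{convexity} over $\zeta$ then gives \eqref{periodiceq}.

If $F=0$ then $K_+=K_-$, and so \eqref{convexity} is an equality. Conversely, suppose $r=1$ and that equality holds for a strictly convex, integrable $\Phi$. Then \eqref{convexity} is an equality with finite sides for almost every $\zeta$. Lemma~\ref{pairing} gives $K_+=K_-$ for these $\zeta$. For smooth $u$, the difference of the two forms is twice the value of the distribution $b$ on $|u|^2$. Hence $b=0$.

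\section{\bf Proof of Theorem~\ref{plane}}
\label{plane_proof}

Fix $t>0$ and suppress it from the notation. For a smooth bounded field $b$ with a smooth bounded potential, the Feynman--Kac--It\^o formula \cite[Chapter~V]{Si} says
\[
p_b(x) = \frac{1}{2\pi t} \, \mathbb{E} \Big[ \exp \Big( i \oint F \cdot d\omega \Big) \cosh \Big( \int_0^t b(\omega_s) \, ds \Big) \Big] .
\]
Here $\omega$ is the Brownian loop of duration $t$ based at $x$, with generator $\Delta$, and the line integral is a Stratonovich integral. Since $p_b$ is real, the formula shows $p_{-b}=p_b$.

Suppose two fields $b_1$ and $b_2$, both bounded by $\beta$, agree on the disk of radius $s$ about $x$. Their potentials differ by a gradient on that disk. So the two integrands agree for every loop that stays in the disk. The Gaussian bound on the probability of leaving the disk yields
\begin{equation} \label{locality}
|p_{b_1}(x)-p_{b_2}(x)| \leq Ce^{-cs^2} ,
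\end{equation}
where $C,c>0$ depend only on $t$ and $\beta$.

Now let $b$ be supported in the disk of radius $s_0$ about the origin. Taking $b_1=b$ and $b_2=0$ in \eqref{locality} shows that $p_b-p_0$ is integrable. For $L>2s_0$ define
\[
b_L(x) = \sum_{k \in \Z^2} (-1)^{k_1} b(x-Lk) .
\]
This field is periodic with mean zero, and so it has a smooth periodic potential. The Bloch average of $\Tr e^{-tP_\zeta}$ equals the integral of $p_{b_L}$ over a period cell. The function $p_{b_L}$ is itself $L\Z^2$-periodic, because reversing the sign of the field does not affect it. Theorem~\ref{periodic}, with $\Phi(E)=e^{-tE}$, therefore gives
\[
\int_{Q_L} (p_{b_L}-p_0) \, dx \geq 0 , \qquad Q_L=(-L/2,L/2)^2 .
\]
For $x \in Q_L$, the fields $b_L$ and $b$ agree on the disk of radius $L/2-s_0$ about $x$. By \eqref{locality},
\[
\int_{Q_L} (p_b-p_0) \, dx \geq -CL^2e^{-c(L/2-s_0)^2} .
\]
Let $L \to \infty$.

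\section{\bf Proof of Theorem~\ref{tile}}
\label{tile_proof}

We use P\'olya's tiling argument \cite{Po}. Suppose $N$ copies of $\Omega$ fill a period cell of the tiling, and transplant $b$ to each copy. Double the cell in one direction, and give the field the opposite sign on the new half. We obtain a bounded field of mean zero on a torus $\T$ made of $2N$ tiles, so that $|\T|=2NA$.

This field has a periodic potential $F$ that belongs to $W^{1,p}$ for all finite $p$, and hence is bounded. Integration by parts on $\T$ shows that the forms of $P_\zeta$ are the integrals \eqref{neumannform}, taken over $\T$ with potential $F+\zeta$.

Restricting a function in $H^1(\T)$ to the tiles preserves its norm and splits these integrals into $2N$ Neumann forms. Each tile is simply connected. By the invariance properties in Section~\ref{notation}, each tile therefore has the eigenvalues $\mu_j$, for every value of $\zeta$. The minimax principle gives
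\[
\Tr (\Lambda-P_\zeta)_+ \leq 2N \sum_j (\Lambda-\mu_j)_+ .
\]
By Theorem~\ref{periodic}, the mean of the left side is at least $|\T|\Lambda^2/4\pi$ when $\Lambda \geq 0$. This proves the first inequality.

If $\mu_n \leq 0$ then the second inequality is obvious. Otherwise take $\Lambda=\mu_n$ in the first, to obtain
\[
\mu_1+\dots+\mu_n \leq n\mu_n - \frac{A}{4\pi}\mu_n^2 \leq \frac{\pi n^2}{A} .
\]

\end{document}
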